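\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\cC}{\mathcal{C}_\kappa}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\var}{var}

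\title[Fractional SDEs with measurable coefficients]{Forward stochastic differential equations with measurable coefficients driven by fractional Brownian motion $H>\frac12$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we solve the equation $dX_t=\sigma(X_t)d^-B_t$, driven by a multi-dimensional fractional Brownian motion with parameter $\frac12<H<1$, without any continuity assumption on $\sigma$. The coefficient is bounded, measurable and uniformly elliptic, and its columns preserve a measure comparable to the Lebesgue measure. For every initial point, we prove weak existence, uniqueness in law among solutions of finite energy, and convergence of the Young solutions of the regularized equations. We also obtain a fractional De Giorgi--Nash theorem: the law of $X_t$ is H\"older continuous in total variation w.r.t.\ the initial point, with constants depending only on $d$, $H$ and the ellipticity bounds.
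\end{abstract}

\maketitle

\section{Introduction}

Let $B=(B^{(1)},\ldots,B^{(d)})$ be a fractional Brownian motion (FBM) with parameter $\frac12<H<1$. Its components are independent centered Gaussian processes with covariance $R(s,t)=\frac12\{s^{2H}+t^{2H}-|t-s|^{2H}\}$. We write $f_{s,t}:=f_t-f_s$. The forward integral \cite{RV} of an $\R^d$-valued process $Y$ is
\begin{equation}\label{forward}
\int_0^t\langle Y_r,d^-B_r\rangle:=\lim_{\epsilon\downarrow0}\frac1\epsilon\int_0^t\langle Y_r,B_{r,r+\epsilon}\rangle dr,
\end{equation}
whenever the limit exists in $L^2(\PP)$. Our subject is the equation
\begin{equation}\label{sde}
X_t=x+\int_0^t\sigma(X_r)d^-B_r,
\end{equation}
where $\sigma:\R^d\to\R^{d\times d}$ is elliptic and merely measurable.

Three methods are available for \eqref{sde}. The pathwise method, based on the Young integral, gives existence for $\sigma\in C^\beta$ with $\beta>\frac{1-H}{H}$ and uniqueness for $\beta>\frac1H$; see \cite{Lyons,NR,FV}. The second method is stochastic sewing \cite{Le}. After a first improvement by Matsuda and Perkowski \cite{MP}, Matsuda and Mayorcas \cite{MM} used it to prove pathwise uniqueness for elliptic $\sigma\in C^\beta$ with $\beta>\frac1{2H}$. They ask which assumptions would give uniqueness in law. The third method writes $X_t$ as a function of $B_t$. It treats some discontinuous coefficients, for $d=1$ in \cite{GLT,TV} and for $d\ge2$ in the work of Hinz, T\"olle and Viitasaari \cite{HTV}. In the latter, $\sigma$ has bounded variation and $\sigma^{-1}$ is curl-free, so that the columns of $\sigma$ commute. None of these results applies to
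\begin{equation}\label{iso}
dX_t=a(X_t)d^-B_t\quad\text{in }\R^2,
\end{equation}
when the scalar function $a$ equals $1$ on a given Borel set and $2$ on its complement.

The integral itself needs much less regularity. Ohashi and Russo \cite{OR} proved that \eqref{forward} exists for $Y=g(\cdot,B)$ under integrability conditions on $g$ alone, and they computed its $L^2(\PP)$-norm. For bounded $g$, the convergence of Riemann sums is proved in \cite{MP}. An isometry for adapted integrands in the Riemann--Liouville case, under conditions on their martingale representation, is given in \cite{dCOR}. It is natural to ask whether equations can be solved at the same level of regularity. The Gaussian regression of \cite{OR} cannot be used for this purpose, because the integrand is now a function of an unknown non-Gaussian process.

We give a positive answer under one structural condition: there is a function $w$, bounded above and away from zero, such that the columns of $w\sigma$ are divergence-free. The columns need not commute, and \eqref{iso} is covered with $w=1/a$. For a Stratonovich equation driven by Brownian motion, this condition puts the generator in the divergence form $(2w)^{-1}\dv(w\sigma\sigma^\top\nabla\,\cdot)$. Our results are therefore a fractional counterpart of the theory of De Giorgi \cite{DG} and Nash \cite{Nash}. Proposition \ref{counter} shows that the condition cannot simply be dropped.

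The proof starts by writing $\dot B$ as a series of independent Ornstein--Uhlenbeck processes $Z=(Z^n)$ in logarithmic time. The density of $(X_t,Z_t)$ then solves a kinetic equation with infinitely many velocity variables. This equation has no diffusion in space, and its transport coefficients are measurable. The main step is Proposition \ref{hypo}: dissipation in the velocities produces $\frac1{2H}$ derivatives in space, up to a logarithm. The exponent $\frac1{2H}$ is used in two ways. It is exactly the regularity needed for uniqueness, and the logarithmic loss is small enough to be tolerated. It is also larger than $\frac12$, which excludes jumps and allows De Giorgi's argument to run.

Several ingredients come from earlier work. Ornstein--Uhlenbeck representations of FBM appear in \cite{CC} and, in logarithmic time, in \cite{BP}. We estimate integrals by the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}, as is done for tracers in incompressible flows \cite{KLO} and for energy solutions \cite{GJ,GP}. The last two papers also suggested our class of uniqueness. The transfer of regularity from velocity to space is classical for kinetic equations with smooth transport (see e.g.\ \cite{AAMN}), and it is combined with De Giorgi's method in \cite{GIMV}. Here there are no Lie brackets and no Fourier analysis. We replace them by a rigidity lemma, which rests on the commutator estimate of \cite{CET} and on a theorem of Fabes and Stroock \cite{FS}.

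\medskip
\noindent\textbf{Notation}: We write $A\lesssim A'$ if $A\le CA'$, and $A\asymp A'$ if also $A'\lesssim A$. Constants depend only on $d$, $H$, the number $\kappa$ below, and any parameters indicated. The columns of a matrix $M$ are $M_1,\ldots,M_d$. The norm of $L^p(\PP)$ is $\|\cdot\|_p$. We denote by $Q$ the open unit ball of $\R^d$, by $H^\gamma$ the $L^2$-Sobolev space of order $\gamma$, and we set
$$\var(u):=\int_{Q^2}|u(x)-u(x')|^2dxdx',\qquad [u]_\gamma^2:=\int_{Q^2}\frac{|u(x)-u(x')|^2}{|x-x'|^{d+2\gamma}}dxdx'.$$

\section{Main results}

Fix $0<\kappa<1$. Let $\cC$ be the set of pairs $\cc=(w,M)$ of Borel functions $w:\R^d\to\R$ and $M:\R^d\to\R^{d\times d}$ such that
\begin{equation}\label{class}
\kappa\le w\le\kappa^{-1},\qquad |Mv|\le\kappa^{-1}|v|,\qquad\langle Mv,v\rangle\ge\kappa|v|^2,\qquad\dv M_k=0,
\end{equation}
for $v\in\R^d$ and $1\le k\le d$. The divergence is taken in the sense of distributions, and $M$ need not be symmetric. To such a pair we attach
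$$\sigma:=M/w,\qquad m(dx):=w(x)dx.$$
We identify pairs which agree a.e.\ and give $\cC$ the weak$^*$ topology of $L^\infty$, for which it is compact and metrizable. A pair is called \emph{smooth} if $w,M\in C_b^\infty$. Mollification preserves \eqref{class}, so every pair is an a.e.\ limit of smooth pairs.

\begin{definition}\label{weak}
A weak solution of \eqref{sde} is a pair $(X,B)$ of continuous processes on $\R_+$, where $B$ is an FBM, such that for every $t\ge0$:
\begin{enumerate}[(i)]
\item $(X_r)_{r\le t}$ and $B$ are conditionally independent given $(B_r)_{r\le t}$;
\item for every $\varphi:\R^d\to\R$ with $\nabla\varphi\in C_b^\infty$,
$$\varphi(X_t)=\varphi(x)+\int_0^t\big\langle(\sigma^\top\nabla\varphi)(X_r),d^-B_r\big\rangle.$$
\end{enumerate}
\end{definition}

Condition (i) says that $X$ does not anticipate the noise. Condition (ii) contains \eqref{sde} and the chain rule. Our first result is the following.

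\begin{theorem}\label{TH1}
Let $d\ge1$ and $\frac12<H<1$. There is a unique family $\{P^{\cc,x};\cc\in\cC,x\in\R^d\}$ of probability measures on $C(\R_+;\R^{2d})$ such that:
\begin{enumerate}[(a)]
\item for smooth $\cc$, $P^{\cc,x}$ is the law of $(X,B)$, where $X$ is the Young solution of \eqref{sde};
\item the map $(\cc,x)\mapsto P^{\cc,x}$ is continuous for the weak convergence of measures.
\end{enumerate}
For every $(\cc,x)$, the canonical process under $P^{\cc,x}$ is a weak solution of \eqref{sde}. Moreover, for every bounded Borel $g:\R_+\times\R^d\to\R^d$, the limit \eqref{forward} with $Y=g(\cdot,X)$ exists in $L^p(P^{\cc,x})$ for all $1\le p<\infty$, and
\begin{equation}\label{intbound}
\Big\|\int_s^t\langle g(r,X_r),d^-B_r\rangle\Big\|_p\lesssim_p\|g\|_\infty|t-s|^H,\qquad0\le s<t.
\end{equation}
\end{theorem}

\begin{theorem}\label{TH2}
Under $P^{\cc,x}$, the variable $X_t$ has a density $p_t(x,\cdot)$ for every $t>0$. There is $\alpha=\alpha(d,H,\kappa)>0$ such that, for all $\cc\in\cC$, $t>0$ and $x,x'\in\R^d$,
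\begin{align}
\int_{\R^d}\big(1+t^{-H}|y-x|\big)^{2d}p_t(x,y)^2dy&\lesssim t^{-dH},\label{nash1}\\
\int_{\R^d}|p_t(x,y)-p_t(x',y)|dy&\lesssim\big(t^{-H}|x-x'|\big)^\alpha.\label{nash2}
\end{align}
\end{theorem}

Theorem \ref{TH1} identifies the solution as the common limit of all smooth approximations in $\cC$. We now characterize it without approximations. For $n\ge0$, let
$$\lambda_n:=n+1-H,\qquad h_n:=\Big(H(2H-1)\frac{\Gamma(n+2-2H)}{\Gamma(2-2H)\,n!}\Big)^{1/2}.$$
Let $(Z^n_t)_{t>0}$, $n\geq0$, be independent centered continuous Gaussian processes in $\R^d$ with covariance $(s/t)^{\lambda_n}I_{d\times d}$ for $s\le t$. We check in Section \ref{liftsec} that
\begin{equation}\label{lift}
B_t=\sum_{n\ge0}h_n\int_0^tr^{H-1}Z^n_rdr
\end{equation}
is an FBM. For each $t$, the law of $Z_t=(Z_t^n)_{n\ge0}$ is the standard Gaussian measure $\mu$ on $\cZ:=(\R^d)^{\mathbb N}$.

Given a weak solution, we enlarge the probability space so that \eqref{lift} holds and $Z$ is conditionally independent of $X$ given $B$. Let $\cF_t$ be generated by $(X_r,Z_r)_{0<r\le t}$. By Definition \ref{weak}(i), the conditional law of $Z$ given $\cF_t$ is its conditional law given $(Z_r)_{r\le t}$.

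Let $\LL:=L^2(m\otimes\mu)$, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle_\LL$. Writing $\nabla_n$ for the gradient in $z_n$, we set
\begin{gather*}
\cE(u):=\sum_n\lambda_n\|\nabla_nu\|^2,\qquad\|u\|_+^2:=\|u\|^2+\cE(u),\\
\|u\|_{(\gamma)}^2:=\int\|u(\cdot,z)\|^2_{H^\gamma(\R^d)}\mu(dz),\qquad\|u\|_*^4:=\int\|u(\cdot,z)\|^4_{L^2(m)}\mu(dz).
\end{gather*}
For $0<s<T$, let $\cV(s,T)$ be the space of weakly continuous $u:[s,T]\to\LL$ such that
$$\sup_{s\le t\le T}\|u_t\|_*+\int_s^T\big(\|u_t\|_+^2+\|u_t\|^2_{(\gamma)}\big)dt<\infty\quad\text{for some }\gamma>\tfrac12.$$
This space plays the role of the energy space $L^\infty_tL^2_x\cap L^2_tH^1_x$ of parabolic equations.

\begin{definition}\label{energy}
A weak solution has finite energy if:
\begin{enumerate}[(E1)]
\item for $0<s<T$ and bounded $\cF_s$-measurable $G$, the measures $\E[G;(X_t,Z_t)\in\cdot\,]$, $s\le t\le T$, have densities $u^G_t$ w.r.t.\ $m\otimes\mu$, and $u^G\in\cV(s,T)$;
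\item the density $\rho_t$ of $(X_t,Z_t)$ satisfies $\sup_{0<t\le1}t^{dH/2}\big\|(1+t^{-H}|\cdot-x|)^d\rho_t\big\|<\infty$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{TH3}
For every $\cc\in\cC$ and $x\in\R^d$, the solution of Theorem \ref{TH1} has finite energy. Every weak solution of finite energy has law $P^{\cc,x}$.
\end{theorem}

The continuity in Theorem \ref{TH1} holds under \emph{weak} convergence of $(w,M)$. This is false for Brownian motion, where a corrector appears. It has the following consequence.

\begin{corollary}\label{homog}
Let $\cc\in\cC$ be periodic, or a typical realization of a stationary ergodic field with values in $\cC$, and let $(\bar w,\bar M)$ be its mean. If $(X^\epsilon,B^\epsilon)$ has law $P^{\cc(\cdot/\epsilon),x}$, then $X^\epsilon-x-\bar w^{-1}\bar MB^\epsilon\to0$ in probability, locally uniformly in time, as $\epsilon\downarrow0$.
\end{corollary}

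\begin{example}
Let $a$ be any Borel function which is bounded above and away from zero. Then $\sigma=aI_{d\times d}$ corresponds to $(w,M)=(1/a,I_{d\times d})$. Its effective coefficient in Corollary \ref{homog} is the harmonic mean of $a$, in every dimension. More generally, if $\psi:\R^d\to\R^d$ is Lipschitz and strongly monotone, Piola's identity shows that $\sigma=a(\nabla\psi)^{-1}$ is covered with $w=\det(\nabla\psi)/a$. The choice $a=1$ gives the commuting case.
\end{example}

Without the last condition in \eqref{class}, the Young solutions need not even be tight.

\begin{proposition}\label{counter}
Let $d=2$. There are $\sigma_n\in C_b^\infty$ converging uniformly to $I_{2\times2}$, and $x_n\to0$, such that the corresponding Young solutions satisfy $|X^n_1|\to\infty$ in probability.
\end{proposition}

Let us state the limits of these results. We claim neither strong existence nor uniqueness among solutions of infinite energy. The weight $w$ is part of the data. The restriction $H>\frac12$ is needed for \eqref{lift}.

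\section{Preliminaries}

\subsection{The Ornstein--Uhlenbeck lift}\label{liftsec}
For $0<s<t$, the binomial series gives
$$\frac{\partial^2R}{\partial s\partial t}(s,t)=H(2H-1)(t-s)^{2H-2}=\sum_{n\ge0}h_n^2(st)^{H-1}(s/t)^{\lambda_n}.$$
Hence \eqref{lift} is an FBM. Since $h_n^2\asymp(n+1)^{1-2H}$, we have, for $N\ge1$,
\begin{equation}\label{sums}
\sum_{n<N}h_n^2\asymp c_N^2:=\sum_{N\le n<2N}h_n^2\asymp N^{2-2H},\qquad\sum_{n\ge N}\frac{h_n^2}{\lambda_n}\lesssim N^{1-2H}.
\end{equation}
Let $B^N$ be the sum over $n<N$ in \eqref{lift}. On $[0,T]$, each component of $(B-B^N)_{s,t}$ has variance at most $|t-s|^{2H}\wedge C_TN^{1-2H}$. By Kolmogorov's criterion, $B^N\to B$ in probability in $C^\beta[0,T]$ for every $\beta<H$.

Each $Z^n$ is a stationary, hence reversible, Ornstein--Uhlenbeck process in the variable $\log t$. Therefore
\begin{equation}\label{fb}
dZ^n_t=-\frac{\lambda_n}tZ^n_tdt+\sqrt{\frac{2\lambda_n}t}\,dW^n_t=\frac{\lambda_n}tZ^n_tdt+\sqrt{\frac{2\lambda_n}t}\,d\widehat W^n_t.
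\end{equation}
Here the $W^n$ are independent Brownian motions for the forward filtration of $Z$, and the $\widehat W^n$ are independent Brownian motions for its backward filtration.

Let $L:=\sum_n\lambda_n(z_n\cdot\nabla_n-\Delta_n)$ be the nonnegative operator associated with $\cE$. Let $\LL_+$ be the domain of $\cE$, and let $\LL_-$ be its dual, with norm $\|\cdot\|_-$. Let $\Pi_N$ be the spectral projection of $L$ on $[0,N]$. In $L^2(\mu)$, its range is a finite-dimensional space of polynomials in $z_0,\ldots,z_{N-1}$. For $1\le k\le d$, we set
$$\sa^k_{\ge N}:=\sum_{n\ge N}h_n\frac{\partial}{\partial z_n^k},\qquad\sa^k:=\sa^k_{\ge0},\qquad\xi^k_{<N}:=\sum_{n<N}h_nz_n^k.$$
By \eqref{sums}, $\|\sa^ku\|^2\lesssim\cE(u)$. The series $\xi^k=\sum_nh_nz_n^k$ diverges, but Gaussian integration by parts defines it as a bounded operator from $\LL_+$ to $\LL_-$:
\begin{equation}\label{xi}
\langle\xi^ku,v\rangle_\LL:=\langle\sa^ku,v\rangle_\LL+\langle u,\sa^kv\rangle_\LL.
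\end{equation}
In this formula, the terms with $n<N$ add up to multiplication by $\xi^k_{<N}$. By \eqref{sums} and the Gaussian tail bound, for $N\ge2$ there is a function $\varrho_N\geq0$ of $z$ such that
\begin{equation}\label{tail}
|\xi_{<N}|\le CN^{1-H}\sqrt{\log N}+\varrho_N,\qquad\|\varrho_N\|_{L^4(\mu)}\lesssim N^{-2}.
\end{equation}
For $u\in\LL_+$ and $f\in\LL_-$, we define the energy at level $N$ by
$$e_N(u,f):=N\|(1-\Pi_N)u\|^2+N^{2H-1}\sum_k\|\sa^k_{\ge N}u\|^2+N^{-1}\|\Pi_{3N}f\|^2+N^{-1}\|u\|_*^2.$$

\begin{lemma}\label{lacunary}
If the positive integers $N_j$ satisfy $N_{j+i}\gtrsim2^iN_j$ for all $i\ge0$, then
$$\sum_je_{N_j}(u,f)\lesssim\|u\|_+^2+\|f\|_-^2+\|u\|_*^2.$$
\end{lemma}

\begin{proof}
For the first and third terms, use the spectral theorem together with $\sum_{N_j<\lambda}N_j\lesssim\lambda$ and $\sum_{3N_j\ge\lambda}N_j^{-1}\lesssim(1+\lambda)^{-1}$. The fourth term is clear. For the second, let $\theta=H-\frac12$. Since $\sum_{n\ge N}h_n^2\lambda_n^{\theta-1}\lesssim N^{-\theta}$, the Cauchy--Schwarz inequality gives
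$$N^{2H-1}\|\sa^k_{\ge N}u\|^2\lesssim\sum_{n\ge N}(N/\lambda_n)^\theta\lambda_n\|\nabla_nu\|^2.$$
It remains to sum over the $N_j\le n$.
\end{proof}

\subsection{The Kolmogorov equation with smooth coefficients}
For an interval $I\subset(0,\infty)$, $u\in L^2(I;\LL_+)$ and $f\in L^2(I;\LL_-)$, we consider
\begin{equation}\label{pde}
w\,\partial_tu+t^{H-1}\sum_k\dv(M_k\,\xi^ku)=wf.
\end{equation}
This means that, for every $\varphi\in C_c^\infty(\R^d)$ and every polynomial $P$ on $\cZ$,
$$\frac d{dt}\langle u_t,\varphi P\rangle_\LL=t^{H-1}\sum_k\langle\xi^ku_t,(\sigma_k\cdot\nabla\varphi)P\rangle_\LL+\langle f_t,\varphi P\rangle_\LL$$
as distributions in $t$. The \emph{Kolmogorov equation} is \eqref{pde} with $f=-t^{-1}Lu$.

Let $\cc$ be smooth. The Young equation generates a flow of diffeomorphisms $\Phi_{s,t}$, which depends continuously on the driving path in $C^\beta$, $\beta>\frac12$ (see \cite{FV}). The flows $\Phi^N$ driven by $B^N$ preserve $m$ by Liouville's theorem, and hence so does $\Phi$. For $0<s\le t$, we set
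\begin{equation}\label{U}
U_{s,t}v(x,z):=\E\big[v(\Phi_{s,t}^{-1}(x),Z_s)\,\big|\,Z_t=z\big].
\end{equation}
These are Markov operators which preserve $m\otimes\mu$, and $U_{s,t}U_{r,s}=U_{r,t}$. The operator $U_{s,t}$ maps the density of the Markov process $(X,Z)$ at time $s$ to its density at time $t$. By a \emph{test function} we mean a smooth compactly supported function of $x$ and finitely many $z_n$.

\begin{lemma}\label{smooth}
Let $\cc$ be smooth, and let $b_0:=3^{1/(2-2H)}$.
\begin{enumerate}[(a)]
\item We have $\|U_{s,t}v\|_*\le\|v\|_*$. If $t\ge b_0s$, then $\|U_{s,t}v\|_*\le\|v\|$.
\item Let $\zeta=\zeta(x)>0$ be smooth with $|\nabla\log\zeta|\le\ell\le1$. If $\zeta v\in\LL$, then $u_t:=\zeta U_{s,t}v$ satisfies
\begin{equation}\label{energyineq}
\|u_t\|^2+\int_s^t\cE(u_r)\frac{dr}r\le\exp\big(C\ell^2(t^{2H}-s^{2H})\big)\|\zeta v\|^2.
\end{equation}
It solves \eqref{pde} with $f=-t^{-1}Lu+t^{H-1}\sum_k(\sigma_k\cdot\nabla\log\zeta)\xi^ku$.
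\item If $v$ is a test function, then $\|u_t\|_{(1)}$ is locally bounded in $t\geq s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $F(z)=\|v(\cdot,z)\|_{L^2(m)}$. Minkowski's inequality gives
$$\|U_{s,t}v(\cdot,z)\|_{L^2(m)}\le\E[F(Z_s)|Z_t=z].$$
The correlation between $Z^n_s$ and $Z^n_t$ is at most $(s/t)^{1-H}$. So (a) follows from Jensen's inequality and Nelson's hypercontractivity theorem.

For (b), we may assume by linearity and density that $v$ is a test function. Define $v^N_t$ by \eqref{U} with $\Phi^N$ in place of $\Phi$, for $N$ large. It depends only on $x,z_0,\ldots,z_{N-1}$. It is smooth, and for every $K$ each of its derivatives is bounded by $C'e^{C'|z|-K|x|}$ for some $C'$, locally in time. By time reversal, it solves the finite-dimensional equation
$$\partial_tv^N+t^{H-1}\sum_k\xi^k_{<N}\,\sigma_k\cdot\nabla v^N+t^{-1}Lv^N=0.$$
The operators $\sigma_k\cdot\nabla$ are antisymmetric in $L^2(m)$. Hence, by \eqref{xi}, $u^N=\zeta v^N$ satisfies
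\begin{align*}
\frac d{dt}\|u^N\|^2&=-\frac2t\cE(u^N)+4t^{H-1}\sum_k\big\langle(\sigma_k\cdot\nabla\log\zeta)\sa^ku^N,u^N\big\rangle_\LL\\
&\le-\frac1t\cE(u^N)+C\ell^2t^{2H-1}\|u^N\|^2.
\end{align*}
Gronwall's lemma gives \eqref{energyineq} for $u^N$. The equation for $\partial_{x_i}v^N$ has the additional term $t^{H-1}\sum_k\xi^k_{<N}\,\partial_{x_i}\sigma_k\cdot\nabla v^N$, which is estimated by \eqref{xi} in the same way. This bounds $\|\zeta\nabla v^N_t\|$ uniformly in $N$, with a constant depending on $\|\nabla\sigma\|_\infty$. Since $\Phi^N\to\Phi$ in probability, $u_t^N\to u_t$ weakly. The bounds and the equation pass to the limit.
\end{proof}

\subsection{A rigidity lemma}
We use the following result of Fabes and Stroock \cite[Theorem 2.1]{FS}. Let $d\ge2$, and let $(a_{ij})$ be a smooth symmetric matrix field with eigenvalues in $[\kappa,\kappa^{-1}]$. Let $v\ge0$ be a smooth solution of $\sum_{i,j}\partial_i\partial_j(a_{ij}v)=0$ in a domain. Then, for every ball $D$ whose concentric dilate $4D$ lies in the domain,
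\begin{equation}\label{RH}
\Big(\frac1{|D|}\int_Dv^{\frac d{d-1}}\Big)^{\frac{d-1}d}\le\frac{C(d,\kappa)}{|D|}\int_Dv.
\end{equation}

\begin{lemma}\label{rigid}
Let $(w,M)\in\cC$ and $\frac12<\gamma<1$. If $u\in H^\gamma(Q)$ and $\dv(uM_k)=0$ in $Q$ for every $k$, then $u$ is constant.
\end{lemma}

\begin{proof}
If $d=1$, then $M$ is constant and the claim is clear. Let $d\ge2$, and let a subscript $\delta$ denote mollification at scale $\delta$. Put $\mathcal R=(uM_k)_\delta-u_\delta(M_k)_\delta$. In $L^2_{\rm loc}(Q)$, we have $\mathcal R=O(\delta^\gamma)$ and $\nabla u_\delta=O(\delta^{\gamma-1})$. Since $(uM_k)_\delta$ and $(M_k)_\delta$ are divergence-free, every $\beta\in C_b^2(\R)$ satisfies
$$\dv\big(\beta(u_\delta)(M_k)_\delta\big)=-\beta'(u_\delta)\dv\mathcal R=-\dv\big(\beta'(u_\delta)\mathcal R\big)+\beta''(u_\delta)\nabla u_\delta\cdot\mathcal R.$$
The right-hand side tends to zero in the sense of distributions, because $2\gamma>1$. Thus $\dv(\beta(u)M_k)=0$. By approximation, $\dv(1_EM_k)=0$ for every level set $E=\{u>c\}$.

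Let $S$ be the symmetric part of $M$. Taking one more divergence gives $\sum_{i,j}\partial_i\partial_j(1_ES_{ij})=0$. We apply \eqref{RH} with
$$v=(1_E)_\delta+\delta,\qquad(a_{ij})=v^{-1}\big((1_ES)_\delta+\delta I_{d\times d}\big),$$
and we let $\delta\downarrow0$. The proportion $\theta_D=|E\cap D|/|D|$ then satisfies $\theta_D^{(d-1)/d}\le C\theta_D$ whenever $\overline{4D}\subset Q$. So either $\theta_D=0$ or $\theta_D\ge C^{-d}$. These balls form a connected family on which $\theta_D$ is continuous, so the same alternative holds for all of them. By Lebesgue's density theorem, $E$ is null or has full measure. Since $c$ is arbitrary, $u$ is constant.
\end{proof}

\begin{lemma}\label{static}
Let $\frac12<\gamma<1$ and $\varepsilon>0$. There is a finite set $\mathcal T\subset C_c^\infty(Q)$ such that, for all $(w,M)\in\cC$ and $u\in H^\gamma(Q)$,
\begin{align}
\var(u)&\le\varepsilon[u]_\gamma^2+\sum_{\varphi\in\mathcal T}\sum_k\Big|\int_QuM_k\cdot\nabla\varphi\Big|^2,\label{S1}\\
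\var(u)&\le\varepsilon[u]_\gamma^2+\sum_{\varphi\in\mathcal T}\Big|\int_Quw\varphi\Big|^2.\label{S2}
\end{align}
\end{lemma}

\begin{proof}
Let $(\varphi_i)$ be dense in $C_c^\infty(Q)$ for the $C^1$-norm. Suppose that \eqref{S1} fails for each of the sets $\mathcal T_n=\{n\varphi_1,\ldots,n\varphi_n\}$. Adding a constant to $u$ changes neither side. So there are pairs $(w^n,M^n)$ and functions $u^n$ of mean zero with
$$\var(u^n)=1,\qquad[u^n]_\gamma^2\le\varepsilon^{-1},\qquad\int_Qu^nM^n_k\cdot\nabla\varphi_i\to0\quad\text{for all }i,k.$$
Along a subsequence, $u^n\to u$ strongly in $L^2(Q)$ and $(w^n,M^n)\to(w,M)$ in $\cC$. Then $u\in H^\gamma(Q)$, $\var(u)=1$ and $\dv(uM_k)=0$, which contradicts Lemma \ref{rigid}.

We prove \eqref{S2} with the larger quantity $2|Q|\|u\|^2_{L^2(Q)}$ on the left. If this failed for all $\mathcal T_n$, the same compactness argument would give $u\ne0$ with $uw=0$, which is impossible. Finally, we take the union of the two finite sets.
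\end{proof}

\section{The analysis of the Kolmogorov equation}

\subsection{Regularity in space}
For $u\in\LL$, $j\ge1$ and $r=2^{-j}$, we set
$$\omega_j(u)^2:=\iint\var\big(u(y+r\,\cdot,z)\big)dy\,\mu(dz).$$
The description of $H^\gamma$ by differences gives, for $0<\gamma<1$,
\begin{equation}\label{besov}
\begin{gathered}
\|u\|_{(\gamma)}^2\asymp_\gamma\|u\|^2+\sum_{j\ge1}4^{\gamma j}\omega_j(u)^2,\\
\iint[u(y+r\,\cdot,z)]^2_\gamma\,dy\,\mu(dz)\lesssim_\gamma\sum_{i\ge0}4^{\gamma i}\omega_{j+i}(u)^2.
\end{gathered}
\end{equation}
For $\varphi\in C_c^\infty(Q)$, we introduce the operators
$$\sA u(y):=\int_Q(uw)(y+rx)\varphi(x)dx,\qquad\sD^ku(y):=\int_Q(uM_k)(y+rx)\cdot\nabla\varphi(x)dx.$$
They act on the space variable only, and they are bounded on $L^2(\R^d)$ uniformly in $r$. Since $\dv M_k=0$, we also have $\|\sD^ku\|\lesssim_\varphi\omega_j(u)$. If $u$ solves \eqref{pde}, then
\begin{equation}\label{local}
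\partial_t\sA u=r^{-1}t^{H-1}\sum_l\xi^l\sD^lu+\sA f\quad\text{in }L^2(I;\LL_-).
\end{equation}

\begin{proposition}\label{hypo}
Let $\cc\in\cC$, $\frac12<\gamma<\frac1{2H}$, $b>1$ and $J\ge1$. Let $I\subset[b^{-1},b]$ be an interval of length at least $2^{-J/H}$. If $u$ solves \eqref{pde} on $I$ and $\int_I\|u_t\|^2_{(\gamma)}dt<\infty$, then
\begin{equation}\label{hypoineq}
\sum_{j\ge J}\frac{2^{j/H}}{\sqrt j}\int_I\omega_j(u_t)^2dt\lesssim_{\gamma,b}\int_I\big(\|u_t\|_+^2+\|f_t\|_-^2+\|u_t\|_*^2\big)dt.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that the right-hand side is finite. The change of variable $t\mapsto t^H/H$ removes the factor $t^{H-1}$ from \eqref{local}. It changes $f$ and the length of $I$ by bounded factors only, so we omit this factor.

Fix $\gamma'\in(\frac12,\gamma)$. We shall first choose a small $\varepsilon$, and then a large $K\ge2$. Let $\mathcal T$ be given by Lemma \ref{static} for $(\gamma',\varepsilon)$. For $j\ge J$, we put
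$$r=2^{-j},\qquad N=N_j=\big\lceil(K2^j\sqrt j)^{1/H}\big\rceil,\qquad\Pi=\Pi_N.$$
Thus $rN^H\asymp K\sqrt j$ and $\log N\lesssim j\log K$.

Divide $I$ into intervals of length comparable to $N^{-1}$, and let $I'$ be one of them. Choose $0\le\psi\in C_c^\infty(I')$ with $\int\psi=1$, $\psi\lesssim N$ and $|\psi'|\lesssim N^2$. We set
$$\bar u=\int\psi_tu_tdt,\qquad\bar f=\int\psi_tf_tdt,\qquad\bar e=\frac1{|I'|}\int_{I'}e_N(u_t,f_t)dt.$$
By convexity, $e_N(\bar u,\bar f)\lesssim\bar e$. In Steps 1 and 2, $\varphi\in\mathcal T$ is fixed and constants may depend on it.

\smallskip
\emph{Step 1: the time average.} We claim that
\begin{equation}\label{step1}
\|\sD^k\bar u\|^2\lesssim K^2jN^{-1}\bar e.
\end{equation}
Let $\eta^k=c_N^{-1}\sum_{N\le n<2N}h_nz_n^k$. This is a standard Gaussian variable, independent of $z_0,\ldots,z_{N-1}$. Let $\E_N$ be the conditional expectation given these coordinates, and put $T_kF=\Pi(\eta^kF)$. Multiplication by $\eta^k$ maps the range of $\Pi$ isometrically into the range of $\Pi_{3N}-\Pi$. Therefore
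$$\|T_kF\|\le\|(\Pi_{3N}-\Pi)F\|.$$
For $P$ in the range of $\Pi$, we have $\sa^l_{\ge N}(\eta^kP)=\delta_{kl}c_NP$. Testing \eqref{xi} against $\eta^kP$ gives, for $F\in\LL_+$,
\begin{equation}\label{algebra}
T_k(\xi^lF)=\delta_{kl}c_N\Pi F+\Pi\big(\xi^l_{<N}\E_N(\eta^kF)\big)+T_k(\sa^l_{\ge N}F).
\end{equation}
The conditional Cauchy--Schwarz inequality gives
$$\|\E_N(\eta^kF)\|\le\|(1-\Pi)F\|,\qquad\|\E_N(\eta^kF)\|_*\le\|F\|_*.$$
Take $F=\sD^l\bar u$. By \eqref{tail} and H\"older's inequality, the last two terms of \eqref{algebra} have norm at most a constant times
$$N^{1-H}\sqrt{\log N}\,\|(1-\Pi)\bar u\|+N^{-2}\|\bar u\|_*+\|\sa^l_{\ge N}\bar u\|\lesssim N^{\frac12-H}\sqrt{\log N}\;\bar e^{1/2}.$$
Next, we apply $T_k$ to \eqref{local} and integrate against $\psi$:
$$\sum_lT_k(\xi^l\sD^l\bar u)=-r\int\psi'_t\,T_k\sA u_t\,dt-rT_k\sA\bar f.$$
The right-hand side has norm $\lesssim rN^{1/2}\bar e^{1/2}$. Since $c_N\asymp N^{1-H}$, we obtain
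$$\|\Pi\sD^k\bar u\|\lesssim\big(rN^H+\sqrt{\log N}\big)N^{-1/2}\bar e^{1/2}.$$
Together with $\|(1-\Pi)\sD^k\bar u\|^2\lesssim N^{-1}\bar e$, this proves \eqref{step1}.

\smallskip
\emph{Step 2: the oscillation in time.} By \eqref{xi}, we have $\Pi(\xi^lF)=\Pi(\xi^l_{<N}F)+\Pi(\sa^l_{\ge N}F)$. Hence \eqref{local} and \eqref{tail} yield
$$\|\partial_t\Pi\sA u_t\|^2\lesssim r^{-2}N^{2-2H}\log N\;\omega_j(u_t)^2+\big(r^{-2}N^{1-2H}+N\big)e_N(u_t,f_t).$$
We use Poincar\'e's inequality on $I'$ for $\Pi\sA u$, and the definition of $e_N$ for $(1-\Pi)\sA u$. Since $(rN^H)^{-2}\log N\lesssim K^{-2}\log K$, we get
\begin{equation}\label{step2}
\int_{I'}\|\sA(u_t-\bar u)\|^2dt\lesssim\frac{\log K}{K^2}\int_{I'}\omega_j(u_t)^2dt+N^{-1}|I'|\,\bar e.
\end{equation}

\smallskip
\emph{Step 3: summation over scales.} The rescaled pairs $\cc(y+r\,\cdot)$ belong to $\cC$. We apply \eqref{S1} to $\bar u(y+r\,\cdot,z)$ and \eqref{S2} to $(u_t-\bar u)(y+r\,\cdot,z)$. We integrate in $(t,y,z)$, use \eqref{besov}, \eqref{step1} and \eqref{step2}, and sum over the intervals $I'$. With $O_j=\int_I\omega_j(u_t)^2dt$, this gives
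$$O_j\le C\varepsilon\sum_{i\ge0}4^{\gamma'i}O_{j+i}+C_\varepsilon\frac{\log K}{K^2}O_j+C_\varepsilon K^2\frac j{N_j}\int_Ie_{N_j}(u_t,f_t)dt,$$
where $C$ depends on neither $\varepsilon$ nor $K$, and $C_\varepsilon$ does not depend on $K$.

Let $\varpi_j=2^{j/H}j^{-1/2}$. Since $1-\frac1{2H}\le\frac12$, we have $\varpi_j\,j/N_j\le1$. The truncated weights $\varpi_j^n=\varpi_j\wedge n4^{\gamma j}$ satisfy
$$\sum_{1\le j\le l}\varpi_j^n4^{\gamma'(l-j)}\lesssim\varpi_l^n$$
uniformly in $n$, because $\gamma'<\gamma<\frac1{2H}$. Moreover, $\sum_j\varpi_j^nO_j<\infty$ by hypothesis. We multiply the inequality for $O_j$ by $\varpi^n_j$ and sum over $j\ge J$. If $\varepsilon$ is small and then $K$ is large, the first two terms on the right are absorbed by the left-hand side. Lemma \ref{lacunary} bounds the third. Letting $n\to\infty$ proves \eqref{hypoineq}.
\end{proof}

From now on, we fix $\gamma_0:=\frac{1+H}{4H}\in(\frac12,\frac1{2H})$. If $\cc$ is smooth and $u_t=U_{s,t}v$, then
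\begin{equation}\label{apriori}
\sup_{s\le t\le T}\|u_t\|_*^2+\int_s^T\big(\|u_t\|_+^2+\|u_t\|^2_{(\gamma_0)}\big)dt\lesssim_{s,T}\|v\|_*^2.
\end{equation}
For test functions $v$, this follows from Lemma \ref{smooth}, Proposition \ref{hypo} and \eqref{besov}. It extends to all $v$ with $\|v\|_*<\infty$ by density. The constant does not depend on the smoothness of $\cc$.

\subsection{Uniqueness and stability}

\begin{proposition}\label{pdeunique}
Let $\cc\in\cC$, $0<s<T$ and $\|v\|_*<\infty$. The Kolmogorov equation has a unique solution $u\in\cV(s,T)$ with $u_s=v$. We denote it by $u_t=U_{s,t}v$.

Moreover, let $\cc^n\to\cc$ be smooth pairs, with operators $U^n$. Assume that $\sup_n\|v^n\|_*<\infty$ and that $w^nv^n\to wv$ weakly in $L^2(dx\otimes\mu)$. Then $w^nU^n_{s,t}v^n\to wU_{s,t}v$ weakly, for every $t\in[s,T]$.
\end{proposition}

\begin{proof}
\emph{Uniqueness.} Let $u\in\cV(s,T)$ be a solution with $u_s=0$. Fix $0\le\varphi\in C_c^\infty(Q)$ with integral one, let $r=2^{-j}$, and write $g_r(y)=\int g(y+rx)\varphi(x)dx$. For $g\in L^2(\R^d)$, we put $\tilde g=(gw)_r/w_r$ and consider the quadratic form
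$$q^k(g):=r^{-1}\int\tilde g\,\sD^kg\,dy=\int(gM_k)_r\cdot\nabla\tilde g\,dy=\int\big[(gM_k)_r-\tilde g\,(M_k)_r\big]\cdot\nabla\tilde g\,dy.$$
The last equality uses $\dv(M_k)_r=0$. Neither the bracket nor $\nabla\tilde g$ changes when a constant is added to $g$. Hence, at the point $y$, both the bracket and $r\nabla\tilde g$ are bounded by $C\var(g(y+r\,\cdot))^{1/2}$. It follows that
$$|q^k(g)|\lesssim r^{-1}\int\var(g(y+r\,\cdot))dy.$$
By polarization, the corresponding bound holds for the symmetric bilinear form $q^k(g,g')$.

We have $\sA u\in L^2(s,T;\LL_+)$ and $\partial_t\sA u\in L^2(s,T;\LL_-)$. So we may test \eqref{local} against $\tilde u=\sA u/w_r$ in $L^2(dy\otimes\mu)$. The contribution of $L$ is nonpositive. Splitting \eqref{xi} at $N=\lceil2^{j/H}\rceil$, we obtain
$$\frac12\frac d{dt}\iint w_r\tilde u_t^2\,dy\,d\mu\le t^{H-1}\sum_k\int\Big[\xi^k_{<N}\,q^k(u_t)+2q^k(\sa^k_{\ge N}u_t,u_t)\Big]d\mu.$$
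By \eqref{tail} and $r^{-1}\asymp N^H$, the right-hand side is at most a constant times
$$N\sqrt j\,\omega_j(u_t)^2+N^{H-2}\|u_t\|_*^2+N^H\omega_j(u_t)\sum_k\|\sa^k_{\ge N}u_t\|.$$
Consequently,
$$\sup_{s\le t\le T}\|(wu_t)_r\|^2\lesssim_{s,T}\Theta_j:=\int_s^T\Big(\sqrt j\,2^{j/H}\omega_j(u_t)^2+e_N(u_t,0)\Big)dt.$$
Proposition \ref{hypo} and Lemma \ref{lacunary} give $\sum_j\Theta_j/j<\infty$. Since the harmonic series diverges, $\liminf_j\Theta_j=0$. Therefore $u=0$.

\smallskip
\emph{Existence and stability.} Let $u^n_t=U^n_{s,t}v^n$. By \eqref{apriori}, a subsequence converges weakly in $L^2(s,T;\LL_+)$ to some $u$, which obeys the same bounds. For $\psi\in L^2(dt\otimes\mu)$, the functions $\iint u^n\psi\,dt\,d\mu$ are bounded in $H^{\gamma_0}(\R^d)$, so they converge strongly in $L^2_{\rm loc}$. The coefficients depend on $x$ only. Hence $w^nu^n\to wu$ and $M^nu^n\to Mu$ weakly in $L^2(s,T;\LL_+)$.

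The equation, integrated from $s$ to $t$, is linear in these two quantities. It follows that $w^nu^n_t$ converges weakly for every $t$. The limit defines a weakly continuous version of $u$, which solves the Kolmogorov equation with $u_s=v$. By uniqueness, the whole sequence converges. Existence follows by taking mollified pairs and $v^n=vw/w^n$.
\end{proof}

\subsection{Estimates of De Giorgi--Nash type}
The results above concern initial laws with a density. To start from a point, we need scale-invariant estimates. Unless stated otherwise, $\cc$ is smooth in this subsection.

For a ball or cube $D$, let $\mathbb X(D)$ be the space of functions on $D\times\cZ$ with norm
$$\|u\|^2_{\mathbb X(D)}:=\cE(1_Du)+\int\|u(\cdot,z)\|^2_{H^{\gamma_0}(D)}\mu(dz).$$
It embeds compactly in $L^2(D\times\cZ)$. This follows from Rellich's theorem, because $\Pi_N$ has finite rank in $L^2(\mu)$ and $\|(1-\Pi_N)u\|^2\le N^{-1}\cE(u)$. Let $\|\cdot\|_{L^1}$ be the norm of $L^1(m\otimes\mu)$. Applying Ehrling's lemma on unit cubes and summing, we get, for every $\varepsilon>0$,
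\begin{equation}\label{ehrling}
\|u\|^2\le\varepsilon\big(\|u\|_+^2+\|u\|^2_{(\gamma_0)}\big)+C_\varepsilon\|u\|_{L^1}^2.
\end{equation}

Fix a center $x_0\in\R^d$. For a constant $R_0\ge d$ chosen in the next lemma, we set
$$\chi(x):=(1+|x|^2/R_0^2)^{d/2},\qquad\cN_t(v):=t^{dH/2}\big\|\chi\big(t^{-H}(\cdot-x_0)\big)v\big\|.$$
Since $1/\chi\in L^2(\R^d)$, we have $\|v\|_{L^1}\lesssim\cN_t(v)$. The process $(\tau^{-H}(X_{\tau t}-x_0),Z_{\tau t})$ corresponds to the pair $\cc(x_0+\tau^H\cdot)\in\cC$. On densities, this scaling preserves the $L^1$-norm and turns $\cN_{\tau t}$ into $\cN_t$ with center $0$. So it is enough to prove the next two lemmas for $t=1$ and $x_0=0$.

\begin{lemma}\label{DF}
There are constants $b\ge2$, $R_0$ and $C_1$ such that
$$\cN_{bt}(U_{t,bt}v)\le\tfrac12\cN_t(v)+C_1\|v\|_{L^1}.$$
\end{lemma}

\begin{proof}
Put $v_\tau=U_{1,\tau}v$. Choose $b\ge2b_0$ with $4b^{-dH/2}\le\frac14$. Since $|\nabla\log\chi|\le d/R_0$, \eqref{energyineq} allows us to choose $R_0$ such that
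\begin{equation}\label{short}
\|\chi v_\tau\|\le2\|\chi v\|,\qquad1\le\tau\le b.
\end{equation}
We have $\chi(b^{-H}x)\le2b^{-dH}\chi(x)+C$, and therefore $\cN_b(v_b)\le\frac14\cN_1(v)+C\|v_b\|$. The norms $\|v_\tau\|$ and $\|v_\tau\|_{L^1}$ are nonincreasing. We average \eqref{ehrling} over $\tau\in[b_0,b]$, and use \eqref{apriori} and Lemma \ref{smooth}(a):
$$\|v_b\|^2\le C\varepsilon\|v_{b_0}\|_*^2+C_\varepsilon\|v\|^2_{L^1}\le C\varepsilon\cN_1(v)^2+C_\varepsilon\|v\|^2_{L^1}.$$
It remains to take $\varepsilon$ small.
\end{proof}

\begin{lemma}\label{overlap}
For every $K$ there is $\delta\in(0,1)$ with the following property. If $\iint v\,dm\,d\mu=0$ and $\cN_t(v)\le K\|v\|_{L^1}$, then $\|U_{t,2t}v\|_{L^1}\le(1-\delta)\|v\|_{L^1}$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $K$. We normalize $\|v\|_{L^1}=2$, so that $v^+$ and $v^-$ are probability densities. Let $g_t$ denote either $U_{1,t}v^+$ or $U_{1,t}v^-$. By \eqref{short}, $\|\chi g_t\|\le4K$ for $1\le t\le2$. By the Cauchy--Schwarz inequality, there are a ball $D$ and $c>0$, which do not depend on $v$ or $\cc$, such that
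\begin{equation}\label{mass}
\nu(g_t\ge c)\ge c,\qquad1\le t\le2.
\end{equation}
Here $\nu$ is the normalized restriction of $dx\otimes\mu$ to $D\times\cZ$.

\smallskip
\emph{Step 1: regularity of truncations.} For $\theta>0$, let $F_t=(1-g_t/\theta)^+$. We claim that, uniformly in $\theta$,
\begin{equation}\label{cacc}
\int_1^2\|F_t\|^2_{\mathbb X(D)}dt\le C_2.
\end{equation}
We have $0\le F\le1$, and Jensen's inequality in \eqref{U} gives $F_t\le U_{s,t}F_s$. Let $\zeta(x)=\exp(-\sqrt{1+|x|^2})$ and $y(t)=\|\zeta F_t\|^2\lesssim1$. By \eqref{energyineq}, for $1\le s\le t\le2$,
\begin{equation}\label{restart}
y(t)\le\|\zeta U_{s,t}F_s\|^2\le y(s)+C(t-s)-\frac12\int_s^t\cE(\zeta U_{s,r}F_s)dr.
\end{equation}
Given $j\geq1$, let $n=\lfloor2^{j/H}\rfloor$ and $t_i=1+i/n$. We restart the equation at each $t_i$, by setting $F^j_t=U_{t_i,t}F_{t_i}$ on $[t_i,t_{i+1})$. Put $\Delta_i=y(t_i)-y(t_{i+1})+2C/n$, so that $\sum_i\Delta_i\lesssim1$. For $t\in[t_i,t_{i+1})$, \eqref{restart} gives $y(t)\ge y(t_{i+1})-C/n$. Since $0\le F\le F^j$, we deduce from \eqref{restart} that
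$$\|\zeta(F^j_t-F_t)\|^2\le\|\zeta F_t^j\|^2-y(t)\le\Delta_i,\qquad\int_{t_i}^{t_{i+1}}\cE(\zeta F^j_r)dr\le2\Delta_i.$$
Therefore
\begin{equation}\label{close}
\int_1^2\|\zeta(F^j_t-F_t)\|^2dt\lesssim2^{-j/H},\qquad\int_1^2\|\zeta F^j_t\|_+^2dt\lesssim1.
\end{equation}
Letting $j\to\infty$, we get $\int_1^2\cE(\zeta F_t)dt\lesssim1$.

Next, Proposition \ref{hypo} with $J=j$ and Lemma \ref{smooth}(b) give
$$\int_{t_i}^{t_{i+1}}\omega_j(\zeta F_t^j)^2dt\lesssim\sqrt j\,2^{-j/H}\int_{t_i}^{t_{i+1}}\big(\|\zeta F_t^j\|_+^2+1\big)dt.$$
To justify this, first replace $F_{t_i}$ by a test function with values in $[0,1]$. Then Lemma \ref{smooth}(c) applies, and the $*$-norm is at most $\|\zeta\|_{L^2(m)}$. The inequality passes to the limit by \eqref{energyineq}. Summing over $i$ and using \eqref{close}, we obtain $\int_1^2\omega_j(\zeta F_t)^2dt\lesssim\sqrt j\,2^{-j/H}$. Since $\gamma_0<\frac1{2H}$, \eqref{besov} yields \eqref{cacc}.

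\smallskip
\emph{Step 2: intermediate values.} There is $\eta\in(0,1)$ such that every function $F$ with
$$0\le F\le1,\qquad\|F\|^2_{\mathbb X(D)}\le8C_2,\qquad\nu(F=0)\ge c,\qquad\nu(F\ge1-\eta)\ge\tfrac14$$
satisfies $\nu(0<F<1-\eta)\ge\eta$. Otherwise, letting $\eta\downarrow0$ and using the compact embedding, we would find a nonconstant indicator function in $\mathbb X(D)$. No such function exists. Indeed, an indicator in $H^{\gamma_0}(D)$ is constant because $\gamma_0>\frac12$, so the function would depend on $z$ only. An indicator in the Gaussian Sobolev space $\mathbb D^{1,2}$ is also constant \cite[Proposition 1.2.6]{Nualart}.

\smallskip
\emph{Step 3: conclusion.} Fix an integer $n_0>8/\eta$, and let $\theta_0=c\eta^{n_0}$. Let $\mathcal S$ be the set of $t\in[1,2]$ with $\nu(g_t<\theta_0)\ge\frac14$. Suppose that $|\mathcal S|\ge\frac14$. Take $\theta=c\eta^i$ with $0\le i<n_0$. By \eqref{mass} and \eqref{cacc}, Step 2 applies to $F_t$ for a set of times of measure at least $\frac18$. Hence
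$$\int_1^2\nu\big(c\eta^{i+1}<g_t<c\eta^i\big)dt\ge\eta/8.$$
These $n_0$ sets are disjoint, which contradicts $n_0\eta/8>1$. Thus $|\mathcal S|<\frac14$.

So there is a time $t\in[1,2]$ at which $U_{1,t}v^+$ and $U_{1,t}v^-$ are both at least $\theta_0$ on a set of $\nu$-measure at least $\frac12$. It follows that
$$\|U_{1,2}v\|_{L^1}\le2-2\|U_{1,t}v^+\wedge U_{1,t}v^-\|_{L^1}\le2-\kappa|D|\theta_0,$$
which proves the lemma.
\end{proof}

\begin{proposition}\label{decay}
There is $\alpha>0$ such that the following holds for every $\cc\in\cC$, $0<s\le t$ and $v$ with $\|v\|_*+\cN_s(v)<\infty$. We have $\cN_t(U_{s,t}v)\lesssim\cN_s(v)$. If $\iint v\,dm\,d\mu=0$, then
$$\cN_t(U_{s,t}v)\lesssim(s/t)^{\alpha H}\cN_s(v).$$
\end{proposition}

\begin{proof}
By Proposition \ref{pdeunique} with $v^n=vw/w^n$, we may assume that $\cc$ is smooth. By \eqref{short}, it is enough to consider $t=b^is$. Let $a_i=\cN_{b^is}(U_{s,b^is}v)$ and $l_i=\|U_{s,b^is}v\|_{L^1}$. Then $l_{i+1}\le l_i$, $l_0\lesssim a_0$ and $a_{i+1}\le\frac12a_i+C_1l_i$. This proves the first claim.

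For the second, we argue as in the proof of Harris' theorem in \cite{HM}. Let $\delta$ be given by Lemma \ref{overlap} for $K=8C_1$, and let $\beta=\delta/(2C_1)$. If $a_i\le8C_1l_i$, then $l_{i+1}\le(1-\delta)l_i$. Otherwise, $a_{i+1}\le\frac34a_i-C_1l_i$. In both cases,
$$l_{i+1}+\beta a_{i+1}\le(1-\delta/2)l_i+\tfrac34\beta a_i.$$
Hence $l_i+\beta a_i$ decays geometrically.
\end{proof}

\begin{corollary}\label{point}
Let $\cc$ be smooth, and let $X$ be the Young solution started at $x$. Then $(X_t,Z_t)$ has a density $\rho^x_t$ w.r.t.\ $m\otimes\mu$. With center $x_0=x$, we have
$$\cN_t(\rho^x_t)\lesssim1,\qquad\|\rho_t^x\|_*\lesssim t^{-dH/2},\qquad\|\rho_t^x-\rho_t^{x'}\|_{L^1}\lesssim\big(t^{-H}|x-x'|\big)^\alpha.$$
\end{corollary}

\begin{proof}
Let $v_s$ be the indicator of $x+s^HQ$ divided by its $m$-measure. Then $\cN_s(v_s)\lesssim1$, so $\cN_t(U_{s,t}v_s)\lesssim1$. By continuity of the flow, the law with density $U_{s,t}v_s$ converges to the law of $(X_t,Z_t)$ as $s\downarrow0$. This gives the density and the first bound. The second follows from Lemma \ref{smooth}(a). The third is trivial if $|x-x'|\ge t^H$. Otherwise, take $s=|x-x'|^{1/H}$. Then $\cN_s(\rho^x_s-\rho_s^{x'})\lesssim1$, and Proposition \ref{decay} applies.
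\end{proof}

\section{Proof of Theorems \ref{TH1}, \ref{TH2} and \ref{TH3}}

\subsection{The analysis of the integrals}
For Borel functions $g_n:\R_+\times\R^d\to\R^d$ and $0\le N<N'<\infty$, we set
$$S_{s,t}:=\sum_{N\le n<N'}h_n\int_s^tr^{H-1}\langle g_n(r,X_r),Z^n_r\rangle dr,\qquad S^*_{s,t}:=\sup_{s\le t'\le t}|S_{s,t'}|.$$

\begin{lemma}\label{ito}
Let $\cc$ be smooth, and let $X$ be the Young solution started at $x$. If $|g_n|\le1$ for all $n$, then, for $1\le p<\infty$ and $0\le s<t$,
\begin{equation}\label{itoineq}
\|S^*_{s,t}\|_p\lesssim_p(N+1)^{\frac12-H}t^{H-\frac12}(t-s)^{\frac12}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $p\ge d$.

\emph{Step 1: invariant initial measure.} Let $s>0$. In this step, $X_r=\Phi_{s,r}(y)$, and we work under the measure $\PP_m=m(dy)\otimes\PP$. Suppose that the $g_n$ are smooth and compactly supported. Subtracting the two identities in \eqref{fb} gives
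$$S_{s,t'}=\sum_{N\le n<N'}\frac{h_n}{\sqrt{2\lambda_n}}\int_s^{t'}r^{H-\frac12}\big\langle g_n(r,X_r),dW^n_r-d\widehat W_r^n\big\rangle.$$
The integrands are H\"older continuous of order larger than $\frac12$. So the integrals against $W^n$ and $\widehat W^n$ exist separately as Young integrals. Those against $W^n$ are It\^o integrals. For those against $\widehat W^n$, we make the pathwise change of variable $y'=\Phi_{s,t}(y)$, which preserves $m$. Then $X_r=\Phi_{r,t}^{-1}(y')$ is adapted to the backward filtration, and they become backward It\^o integrals.

Under $\PP_m$, each $X_r$ has distribution $m$. The Burkholder--Davis--Gundy and Minkowski inequalities therefore give
$$\|S^*_{s,t}\|^2_{L^{2p}(\PP_m)}\lesssim_p\sum_{N\le n<N'}\frac{h_n^2}{\lambda_n}\int_s^tr^{2H-1}\|g_n(r,\cdot)\|^2_{L^{2p}(m)}dr.$$
By density, this holds for all $g_n\in L^2(s,t;L^{2p}(m))$.

\emph{Step 2: compact support.} We return to the solution started at $x$. Suppose that $|g_n|\le1$ and that $g_n(r,y)=0$ for $|y-x|>Kt^H$, where $K\ge1$. After time $s>0$, the law of $(X,Z)$ has density $\rho^x_s(X_s,Z_s)$ w.r.t.\ its law under $\PP_m$. Hence
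$$\|S^*_{s,t}\|_p\le\|\rho_s^x\|^{1/p}\|S^*_{s,t}\|_{L^{2p}(\PP_m)}.$$
For $s\ge t/2$, Step 1, \eqref{sums} and Corollary \ref{point} give
\begin{equation}\label{compact}
\|S^*_{s,t}\|_p\lesssim_pK^{\frac d{2p}}(N+1)^{\frac12-H}t^{H-\frac12}(t-s)^{\frac12}.
\end{equation}
On $[2^{-i-1}t,2^{-i}t]$, the same argument gives the bound for $[t/2,t]$ multiplied by $2^{-iH(1-d/(2p))}$. Summing over $i$, we obtain \eqref{compact} for all $0\le s<t$.

\emph{Step 3: localization.} A similar localization is outlined in \cite{GP}. Take $N=0$, and let every $g_n$ be a fixed row of $\kappa\sigma$, multiplied by a smooth cutoff which equals one on $x+Kt^HQ$ and vanishes outside $x+2Kt^HQ$. As $N'\to\infty$, the process $S_{0,\cdot}$ converges to a Young integral. Until $X$ leaves the smaller ball, this integral is a coordinate of $\kappa(X-x)$. So \eqref{compact} and Markov's inequality give
\begin{equation}\label{exit}
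\PP\Big(\sup_{r\le t}|X_r-x|\ge Kt^H\Big)\lesssim_qK^{\frac d2-q}\quad\text{for all }q\ge d.
\end{equation}
Finally, we split general $g_n$ according to the ball $\{|y-x|\le t^H\}$ and the annuli $\{2^{i-1}t^H<|y-x|\le2^it^H\}$, $i\ge1$. The contribution of the $i$-th annulus vanishes outside the event in \eqref{exit} with $K=2^{i-1}$. By H\"older's inequality, \eqref{compact} with exponent $2p$, and \eqref{exit} with $q$ large, the $L^p(\PP)$-norms of the contributions are summable. This proves \eqref{itoineq}.
\end{proof}

\subsection{The identification of the law}
Consider a law of $(X,Z)$, where $X$ is continuous with $X_0=x$ and $Z$ is the Gaussian process of Section 2. We call it a \emph{Kolmogorov law} for $(\cc,x)$ if (E1) and (E2) hold and every $u^G$ solves the Kolmogorov equation.

\begin{lemma}\label{lawunique}
For each $(\cc,x)$, there is at most one Kolmogorov law.
\end{lemma}

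\begin{proof}
Let $\rho$ and $\rho'$ be the densities associated with two such laws. By Proposition \ref{pdeunique}, $\rho_t-\rho'_t=U_{s,t}(\rho_s-\rho'_s)$. By (E2), $\cN_s(\rho_s-\rho_s')$, with center $x$, stays bounded as $s\downarrow0$. Proposition \ref{decay} then gives $\rho_t=\rho_t'$.

Next, let $G=\prod_{i\le n}\psi_i(X_{t_i},Z_{t_i})$, with bounded $\psi_i$ and $0<t_1<\cdots<t_n$. Let $G'$ be the product of the first $n-1$ factors. Then $u^G_t=U_{t_n,t}(\psi_nu^{G'}_{t_n})$ for $t\ge t_n$. By induction on $n$, all finite-dimensional distributions agree.
\end{proof}

\begin{lemma}\label{limit}
Let $\cc^n\to\cc$ be smooth pairs, let $x_n\to x$, and let $X^n$ be the Young solutions. Then $(X^n,Z,B)$ converges in law to a triple $(X,Z,B)$ satisfying \eqref{lift}, and the law of $(X,Z)$ is the Kolmogorov law for $(\cc,x)$. For every $t$, the processes $(X_r)_{r\le t}$ and $Z$ are conditionally independent given $(B_r)_{r\le t}$. Moreover, Corollary \ref{point} and \eqref{itoineq} remain valid for the limits.
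\end{lemma}

\begin{proof}
Applying \eqref{itoineq} to the rows of $\sigma^n$ shows that $(X^n)$ is tight. Let $(X,Z,B)$ be a subsequential limit in law. Since the law of $(Z,B)$ does not depend on $n$, the relation \eqref{lift} persists. For the same reason, $\E[G(X^n)\Psi(Z)]\to\E[G(X)\Psi(Z)]$ for bounded continuous $G$ and bounded measurable $\Psi$. If $G$ depends only on the path up to time $t$, the identity
$$\E[G(X^n)\Psi(Z)]=\E\big[G(X^n)\,\E[\Psi(Z)|(B_r)_{r\le t}]\big]$$
thus passes to the limit. This is the conditional independence.

The first two bounds of Corollary \ref{point} pass to the limit by weak compactness, and they give (E2). Let $G$ be a bounded continuous function of $(X,Z)$ at finitely many times in $(0,s]$. For the smooth pairs, the Markov property gives $u^{G,n}_t=U^n_{s,t}u^{G,n}_s$. Also, $|u^{G,n}_s|$ is at most $\|G\|_\infty$ times the density of $(X^n_s,Z_s)$, and $w^nu_t^{G,n}\to wu^G_t$ weakly. So Proposition \ref{pdeunique} yields $u^G_t=U_{s,t}u^G_s$. The bound \eqref{apriori} for $u^G$ depends on $G$ only through $\|G\|_\infty$. By bounded approximation in $L^1(\PP)$ and weak compactness, (E1) and the equation extend to all bounded $\cF_s$-measurable $G$.

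Thus the limit is a Kolmogorov law, and the whole sequence converges by Lemma \ref{lawunique}. The third bound of Corollary \ref{point} persists by lower semicontinuity of the total variation. Inequality \eqref{itoineq} passes to the limit for continuous $g_n$ by Fatou's lemma. It extends to Borel $g_n$ by bounded approximation, almost everywhere for the measure $\PP(X_r\in dy)dr$.
\end{proof}

We define $P^{\cc,x}$ as the law of $(X,B)$ in Lemma \ref{limit}. By Lemma \ref{lawunique}, it does not depend on the approximating sequence.

To handle forward integrals, we need one more formula. Solving the first equation in \eqref{fb} from time $r>0$ gives
\begin{equation}\label{regress}
\frac1\epsilon\int_r^{r+\epsilon}\tau^{H-1}Z^n_\tau d\tau=r^{H-1}k_n(r,\epsilon)Z^n_r+\frac1\epsilon\int_r^{r+\epsilon}l_n(q,r+\epsilon)dW^n_q,
\end{equation}
where
$$k_n(r,\epsilon)=\frac1\epsilon\int_r^{r+\epsilon}\Big(\frac r\tau\Big)^{\lambda_n+1-H}d\tau,\qquad l_n(q,q')=\sqrt{\frac{2\lambda_n}q}\int_q^{q'}\tau^{H-1}\Big(\frac q\tau\Big)^{\lambda_n}d\tau.$$
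We have $0\le k_n\le1$, and $k_n(r,\epsilon)\to1$ as $\epsilon\downarrow0$. For $n\ge1$, we have $\lambda_n-H\gtrsim\lambda_n$, so that $0\le l_n(q,q')\lesssim\lambda_n^{-1/2}q^{H-1/2}$.

\medskip
\noindent\textbf{Proof of Theorem \ref{TH2}:} We have $p_t(x,y)=w(y)\int\rho_t^x(y,z)\mu(dz)$. So \eqref{nash1} and \eqref{nash2} follow from Corollary \ref{point} and Lemma \ref{limit}. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{TH1}:} Property (a) is Lemma \ref{limit} for a constant sequence. Property (b) follows from that lemma by a diagonal argument, since the smooth pairs are dense in the metrizable space $\cC$. Their density also shows that (a) and (b) determine the family.

Next, we construct the forward integral. By the conditional independence in Lemma \ref{limit}, the $W^n$ are Brownian motions for $(\cF_t)$. Let $|g|\le1$. By \eqref{itoineq}, the limit
$$\mathcal I_{s,t}(g):=\lim_{N\to\infty}\int_s^t\langle g(r,X_r),\dot B^N_r\rangle dr$$
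exists in $L^p(\PP)$. By \eqref{sums}, $\|\dot B^N_r\|_p\lesssim_pN^{1-H}r^{H-1}$. So, for every $N\ge1$,
$$\|\mathcal I_{s,t}(g)\|_p\lesssim_pN^{1-H}t^{H-1}(t-s)+N^{\frac12-H}t^{H-\frac12}(t-s)^{\frac12}.$$
The choice $N=\lceil t/(t-s)\rceil$ gives the bound in \eqref{intbound}.

We now identify $\mathcal I_{0,t}(g)$ with \eqref{forward}. For fixed $N$, we have $\epsilon^{-1}B^N_{r,r+\epsilon}\to\dot B^N_r$ in $L^1(0,t;L^p(\PP))$. It is therefore enough to prove that, uniformly in $\epsilon\le1$ and $N'>N\ge1$,
\begin{equation}\label{high}
\Big\|\frac1\epsilon\int_0^t\big\langle g(r,X_r),(B^{N'}-B^N)_{r,r+\epsilon}\big\rangle dr\Big\|_p\lesssim_{p,t}N^{\frac12-H}.
\end{equation}
We insert \eqref{regress}. The first term gives $S_{0,t}$ with $g_n=k_n(\cdot,\epsilon)g$, which is bounded by \eqref{itoineq}. By the stochastic Fubini theorem, the second term gives the It\^o integral
$$\sum_{N\le n<N'}h_n\int_0^{t+\epsilon}\Big\langle\frac1\epsilon\int_{(q-\epsilon)^+}^{q\wedge t}l_n(q,r+\epsilon)g(r,X_r)dr,\,dW^n_q\Big\rangle.$$
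Its quadratic variation is at most $C(t+1)^{2H}\sum_{n\ge N}h_n^2/\lambda_n$. By \eqref{sums}, this proves \eqref{high}.

It remains to check Definition \ref{weak}. Condition (i) is contained in Lemma \ref{limit}. For (ii), let $\cc^n$ be the mollifications of $\cc$, and let $x_n=x$. Then $g^n=(\sigma^n)^\top\nabla\varphi$ converges boundedly and a.e.\ to $g=\sigma^\top\nabla\varphi$. The chain rule for Young integrals and \eqref{itoineq} give
\begin{equation}\label{chain}
\E\Big|\varphi(X_t^n)-\varphi(x)-\int_0^t\langle g^n(X^n_r),\dot B^N_r\rangle dr\Big|\lesssim_{\varphi,t}N^{\frac12-H}.
\end{equation}
By \eqref{nash1} and the Cauchy--Schwarz inequality, every bounded Borel $\psi$ satisfies
$$\E\int_0^t|\psi(X^n_r)||\dot B_r^N|dr\lesssim_N\int_0^tr^{H-1}\Big(\int_{\R^d}\frac{|\psi(x+r^Hy)|^4}{(1+|y|)^{2d}}dy\Big)^{\frac14}dr,$$
and the same holds for $X$. The right-hand side tends to zero when $\psi\to0$ boundedly and a.e. For fixed $N$ and large $n$, we may thus replace $g^n$ and $g$ by one bounded continuous function, with an arbitrarily small error. Convergence in law and Fatou's lemma then give \eqref{chain} for $(X,g)$. Letting $N\to\infty$, we obtain $\varphi(X_t)-\varphi(x)=\mathcal I_{0,t}(g)$, which is (ii). \qed

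\medskip
\noindent\textbf{Proof of Theorem \ref{TH3}:} In Lemma \ref{limit}, $X$ and $Z$ are conditionally independent given $B$. So $(X,Z)$ is the enlargement used in Definition \ref{energy}, and the solution of Theorem \ref{TH1} has finite energy.

Conversely, consider any weak solution of finite energy. By Lemma \ref{lawunique}, it is enough to show that each $u=u^G$ in (E1) solves the Kolmogorov equation. Let $\varphi\in C_c^\infty(\R^d)$ and $g=\sigma^\top\nabla\varphi$. Let $P$ be a Hermite polynomial in $z_0,\ldots,z_{N-1}$, with $LP=\lambda P$. Then $r^\lambda P(Z_r)$ is an $(\cF_r)$-martingale. For $s<t\le T$, we multiply the $L^2(\PP)$-limit
$$\varphi(X_t)-\varphi(X_s)=\lim_{\epsilon\downarrow0}\frac1\epsilon\int_s^t\langle g(X_r),B_{r,r+\epsilon}\rangle dr$$
by $G\,t^\lambda P(Z_t)$ and take expectations. The left-hand side gives $t^\lambda\langle u_t,\varphi P\rangle_\LL-s^\lambda\langle u_s,\varphi P\rangle_\LL$. On the right, the contribution of $B^N$ converges to
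$$\int_s^tr^{\lambda+H-1}\sum_k\langle u_r,\xi^k_{<N}\,g^kP\rangle_\LL\,dr.$$
Given $\cF_r$, the processes $Z^n$ with $n\ge N$ are independent of $P(Z_t)$. By \eqref{regress} and Gaussian integration by parts, the contribution of $B-B^N$ equals
$$\int_s^tr^{\lambda+H-1}\sum_{n\ge N}h_nk_n(r,\epsilon)\sum_k\Big\langle\frac{\partial u_r}{\partial z_n^k},g^kP\Big\rangle_\LL dr.$$
Since $\sum_nh_n\|\nabla_nu_r\|\lesssim\|u_r\|_+$, dominated convergence allows us to replace $k_n$ by $1$ in the limit. Adding the two contributions and using \eqref{xi}, we get
$$t^\lambda\langle u_t,\varphi P\rangle_\LL-s^\lambda\langle u_s,\varphi P\rangle_\LL=\int_s^tr^{\lambda+H-1}\sum_k\langle\xi^ku_r,(\sigma_k\cdot\nabla\varphi)P\rangle_\LL\,dr.$$
This is the Kolmogorov equation tested against $\varphi P$. \qed

\section{Proof of Corollary \ref{homog} and Proposition \ref{counter}}

\noindent\textbf{Proof of Corollary \ref{homog}:} By periodicity or by the ergodic theorem, $\cc(\cdot/\epsilon)\to(\bar w,\bar M)$ in $\cC$. The limit is a smooth pair, whose Young solution is $x+\bar w^{-1}\bar MB$. We conclude by Theorem \ref{TH1}(b). \qed

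\medskip
For Proposition \ref{counter}, we use Ledrappier's invariance principle \cite{Led} (see also \cite{AV}) in the following form. Let $\vartheta$ be an invertible ergodic measure-preserving transformation of a standard probability space. Let $\mathcal B$ be a sigma-algebra with $\vartheta^{-1}\mathcal B\subset\mathcal B$, whose iterates generate. Let $\mathsf G$ be a $\mathcal B$-measurable $SL_2(\R)$-valued map with $\log\|\mathsf G\|$ integrable. If the Lyapunov exponents of the cocycle $(\vartheta,\mathsf G)$ vanish, then every invariant measure of the projective cocycle which projects to $\PP$ has a $\mathcal B$-measurable disintegration.

\medskip
\noindent\textbf{Proof of Proposition \ref{counter}:} For $0<a<1$, let $\sigma^a$ have columns $(1,0)^\top$ and $(-a\sin x_1,1+a\cos x_1)^\top$. Take $B$ two-sided, and let $\mathsf G_t$ solve the linear Young equation
$$d\mathsf G_t=\frac12\begin{pmatrix}0&-1\\1&0\end{pmatrix}\mathsf G_t\,dB^{(1)}_t+\frac a2\begin{pmatrix}1&0\\0&-1\end{pmatrix}\mathsf G_t\,dB_t^{(2)},\qquad\mathsf G_0=I_{2\times2}.$$
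Let $X$ solve \eqref{sde} with coefficient $\sigma^a$ and initial point $(\theta,0)$, and let $v=(\cos\frac\theta2,\sin\frac\theta2)^\top$. By the chain rule, $X^{(1)}_t$ is twice the argument of $\mathsf G_tv$, and
\begin{equation}\label{lyap}
X^{(2)}_t=B_t^{(2)}+2\log|\mathsf G_tv|.
\end{equation}

The matrices $\mathsf G_n$ form a cocycle over the unit shift of the increments of $B$, which is ergodic. The usual estimate for linear Young equations shows that $\log\|\mathsf G_1\|$ is integrable. We claim that the top Lyapunov exponent $\Lambda$ is positive.

Suppose that $\Lambda=0$. By compactness, the projective cocycle has an invariant measure which projects to $\PP$. Let $(\pi_\omega)$ be its disintegration. We apply the invariance principle to the cocycle and to its inverse. It shows that $\pi_\omega$ is measurable both w.r.t.\ $(B_t)_{t\ge0}$ and w.r.t.\ $(B_t)_{t\le0}$.

The Gaussian spaces of these two processes make a positive angle, because multiplication by $1_{(0,\infty)}$ is bounded on the homogeneous Sobolev space $\dot H^{1/2-H}(\R)$. For jointly Gaussian families, the maximal correlation is the cosine of this angle \cite[Chapter 10]{Janson}. So the two sigma-algebras have trivial intersection, and $\pi_\omega=\pi$ is deterministic.

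Thus $\pi$ is invariant under every matrix in the support of the law of $\mathsf G_1$. Linear paths belong to the support of FBM in H\"older norm, so these matrices include all rotations and all matrices $\mathrm{diag}(e^\tau,e^{-\tau})$. No probability measure on the projective line is invariant under both families. Hence $\Lambda>0$.

By Oseledets' theorem, Fubini's theorem and \eqref{lyap}, there is $\theta\in[0,2\pi]$ such that $X^{(2)}_n/n\to2\Lambda$ a.s. The process $n^{-H}X_{nt}$ solves \eqref{sde} with coefficient $\sigma^a(n^H\cdot)$ and initial point $(n^{-H}\theta,0)$, driven by the FBM $n^{-H}B_{nt}$. Its norm at time $1$ tends to infinity a.s., because $H<1$. Moreover, $|\sigma^a(n^H\cdot)-I_{2\times2}|\le a$. It remains to let $a\downarrow0$ and to choose $n=n(a)$ large enough. \qed

\end{document}
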